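\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{\bf On Lipschitz extension into $\ell_q^n$\\ and a conjecture of Naor and Rabani}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $e(Y,X)$ be the factor by which the Lipschitz constant may have to grow
when a map from a subset of $Y$ into $X$ is extended to all of $Y$.
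We show that for every $q>2$
$$
\frac{n^{\min\{1/q,\;1/2-1/q\}}}{C\log^3 n}\le e(\ell_2,\ell_q^n)\le n^{\min\{1/q,\;1/2-1/q\}},
$$
where $C$ is universal. Thus the better of the bounds given by the theorems of
McShane and Kirszbraun has the right exponent. This is a case of a formula
valid for all $2$-convex symmetric norms. We apply the construction to maps
from $k$-point subsets of $\ell_p$ into $\ell_q$. For $1<p<\infty$,
$r=\min\{p,2\}$ and $2<q\le 2r$ the extension constant turns out to be
$(\log k)^{1/r-1/q+o(1)}$. For all $1<p\le 2<q<\infty$ it exceeds
$(\log k)^{1/p-1/2}$ by a power of $\log k$, which proves a conjecture of
A.~Naor and Y.~Rabani except at its endpoint $p=1$.
\end{abstract}
{\renewcommand{\thefootnote}{}
\footnotetext{{\bf Subject classification:} 46B85, 46B07, 54C20.}}

\section{Introduction}

Let $Y,X$ be Banach spaces and $0<\alpha\le 1$. For $A\subset Y$ and
$f:A\to X$ we write
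$$
[f]_\alpha:=\sup_{a\neq b}\frac{\|f(a)-f(b)\|}{\|a-b\|^{\alpha}}.
$$
By $e^{\alpha}(Y,X)$ we mean the infimum of those $M$ for which every such $f$
has an extension $F:Y\to X$ with $[F]_\alpha\le M[f]_\alpha$. We put
$e(Y,X):=e^1(Y,X)$, and write $e_k(Y,X)$ when only sets $A$ with at most $k$
points are allowed. The letter $C$ stands for universal constants and $C_{p,q}$
for constants which depend on $p,q$. Their values may change from line to line.
\smallskip

\noindent
A space $X=(\R^n,\|\cdot\|)$ is called symmetric if its norm is invariant under
permutations and changes of signs of the coordinates, and the coordinate
vectors have norm $1$. Its fundamental function is
$$
\lambda(m):=\|1_S\|,\;\;\mbox{where}\;S\subset[n]:=\{1,\dots,n\},\;|S|=m.
$$
We say that $X$ is $r$-convex if
$\|(\sum_j|x_j|^r)^{1/r}\|\le(\sum_j\|x_j\|^r)^{1/r}$ for all finite sequences
$(x_j)$ in $X$, the operations on the left being coordinatewise. An $r$-convex
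space is $s$-convex for $1\le s\le r$ (see \cite{LT}, Section 1.d), and
$\ell_q^n$ is $q$-convex. We define
$$
K_r(X):=\min_{1\le B\le n}\frac{B^{1/r}\lambda(\lceil n/B\rceil)}{\lambda(B)}.
$$
Our first result says that this number governs the extension of maps into $X$.

\begin{theorem}\label{th1}
Let $n\ge 2$, $1\le r<\infty$, and let $X$ be an $n$-dimensional symmetric
space which is $\max\{r,2\}$-convex.
\begin{enumerate}
\item For each $1\le p\le r$ there are finite sets $A\subset V\subset\ell_p$
with $\log|V|\le Cn\log^3n$ and a map $f:A\to X$ with $[f]_{p/r}\le 1$, such
that every extension $F:V\to X$ of $f$ satisfies
$$
[F]_{p/r}\ge \frac{K_r(X)}{C\log^3 n}.
$$
\item If $r\ge 2$, then $e^{2/r}(\ell_2,X)\le K_r(X)$.
\end{enumerate}
\end{theorem}

\noindent
In particular, for each $2$-convex symmetric space the constant $e(\ell_2,X)$
equals $K_2(X)$ up to a factor $C\log^3n$.
\smallskip

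\noindent
There are two classical ways to extend a Lipschitz map from a subset of
$\ell_2$ into $\ell_q^n$, $q>2$. One can extend each coordinate by the theorem
of E.~McShane \cite{McS}, which costs $n^{1/q}$. One can also pass to the
Euclidean norm and use the theorem of M.~Kirszbraun \cite{Kir}, which costs
$n^{1/2-1/q}$. Linear operators on subspaces of $\ell_2$ extend with no loss,
so they give no lower bound here. Nevertheless A.~Naor \cite{Nao1} proved that
$e(\ell_2,\ell_q)=\infty$ for $2<q<\infty$. Theorem \ref{th1} gives the power of
$n$ at which this failure takes place, for Lipschitz maps ($r=2$) as well as
for H\"older maps.

\begin{corollary}\label{cor1}
For $2\le r\le q<\infty$ and $n\ge2$ we have
$$
\frac{n^{\min\{1/q,\;1/r-1/q\}}}{C\log^3 n}\le e^{2/r}(\ell_2,\ell_q^n)\le n^{\min\{1/q,\;1/r-1/q\}}.
$$
\end{corollary}
\begin{proof}
Here $\lambda(m)=m^{1/q}$. The quotient in the definition of $K_r$ is at least
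$B^{1/r-2/q}n^{1/q}$, with equality for $B=1$ and $B=n$. Since this expression
is monotone in $B$, we get $K_r(\ell_q^n)=\min\{n^{1/q},n^{1/r-1/q}\}$.
\end{proof}

\begin{remark}
In the Lipschitz case the domain can be replaced by $\ell_2^n$, with $\log^4n$
in place of $\log^3n$. Indeed, apply Theorem \ref{th1} to $\ell_q^m$, where
$m=\lfloor n/(C\log^3n)\rfloor$, and embed $V$ into $\ell_2^n$ with distortion
$2$ by the Johnson--Lindenstrauss lemma \cite{JL}.
\end{remark}

\noindent
We turn to extension from finite sets. The study of $e_k(\ell_p,\ell_q)$ goes
back to M.~Marcus and G.~Pisier \cite{MP} and to W.~Johnson and
J.~Lindenstrauss \cite{JL}, whose results together give
$e_k(\ell_p,\ell_2)=(\log k)^{1/p-1/2+o(1)}$ for $1\le p\le 2$. If
$q\le 2\le p<\infty$, the constant stays bounded. This is due to K.~Ball
\cite{Bal} and to Naor, Peres, Schramm and Sheffield \cite{NPSS} for $q>1$; for
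$q=1$ see \cite{Nao2}.
\smallskip

\noindent
Much less was known for $q>2$. Let $1<p<\infty$ and $r=\min\{p,2\}$. The
exponent of $\log k$ was known to lie between
$$
\max\Big\{\frac1r-\frac12,\;\frac{q-r}{q^2}\Big\}\;\;\;\mbox{and}\;\;\;\frac1r.
$$
The lower bounds come from \cite{JL} and from Naor's example \cite{Nao1} (see
also Lemma 1.13 in \cite{LN}). The upper bound holds for all Banach targets and
was proved by J.~Lee and A.~Naor \cite{LN} for $p\le2$ and by A.~Naor and
K.~Ren \cite{NRe} for $p>2$. A.~Naor and Y.~Rabani list these gaps as open
problems in Section 1.3 of \cite{NR}. They point out that for $p\le 2$ the
reduction to linear operators used in \cite{JL} cannot give an exponent above
$1/p-1/2$, and they conjecture that
\begin{equation}\label{conj}
\lim_{k\to\infty}\frac{e_k(\ell_p,\ell_q)}{(\log k)^{1/p-1/2}}=\infty,\;\;\mbox{for}\;1\le p\le 2<q<\infty.
\end{equation}
Naor's example confirms (\ref{conj}) only for $p>3/2$, and then for a range of
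$q$ which depends on $p$.
\smallskip

\noindent
To formulate our second result we put $u:=1-1/r$, $v:=1/2-1/q$ and
$$
\gamma:=
\begin{cases}
v & \mbox{if }\;2v\le u,\\
v^2/(3v-u) & \mbox{if }\;v\le u\le 2v,\\
u^2/(u+v) & \mbox{if }\;u\le v.
\end{cases}
$$

\begin{theorem}\label{th2}
Let $1<p<\infty$, $2<q<\infty$ and $r=\min\{p,2\}$. Then for all $k\ge16$
\begin{equation}\label{main}
\frac{(\log k)^{1/r-1/2+\gamma}}{C_{p,q}(\log\log k)^5}\le e_k(\ell_p,\ell_q)\le C_{p,q}(\log k)^{1/r-1/q}.
\end{equation}
\end{theorem}

\noindent
The condition $2v\le u$ means that $q\le 2r$, and then the two exponents in
(\ref{main}) coincide. Moreover $\gamma$ is always positive. So we obtain two
corollaries.

\begin{corollary}\label{cor2}
If $1<p<\infty$ and $2<q\le 2r$, then
$e_k(\ell_p,\ell_q)=(\log k)^{1/r-1/q+o(1)}$.
\end{corollary}

\begin{corollary}
The conjecture (\ref{conj}) is true for all $1<p\le 2<q<\infty$.
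\end{corollary}

\noindent
For instance the exponent for the pair $(\ell_2,\ell_4)$, previously placed
between $1/8$ and $1/2$, equals $1/4$. For maps on $\ell_2$ this exponent had
been reached with specially built targets, see \cite{MN}. If $1<p<2$, the
target $\ell_{2p}$ gives the exponent $1/(2p)$, whereas the best one recorded in
\cite{NR} for arbitrary Banach targets is $\max\{1/4,1/p-1/2\}$. We do not
determine the exponent of $\log k$ when $q>2r$, and our method gives nothing
towards (\ref{conj}) at $p=1$. We have not tried to optimize the logarithmic
factors.
\smallskip

\noindent
The main point of the paper is the example in Theorem \ref{th1}. A vector
$z\in\R^n$ is stored in about $\log^3n$ rounded copies. Each copy has its own
mesh and its own partition of the coordinates into cells, and the metric only
records in which cells two copies disagree. The partitions are chosen so that
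every set of coordinates is well scattered by one of them. Hence all the copies
together control $z$ with a gain of $K_r(X)$. On the other hand, an extension has
to move by a fixed proportion when $z$ moves, and the divergence theorem shows
that some single copy must carry a $1/\log^3 n$ share of this motion, with no
gain. Averaging a Lipschitz map and estimating its derivative is an idea which
goes back to J.~Lindenstrauss \cite{Lin}; see also \cite{JL}, \cite{MN}. Our set
$V$ consists of two copies of one set joined point by point, as do the examples
in \cite{JLS} and \cite{NR}. The upper estimates are obtained by combining
known tools, which we name where they are used.

\section{Preliminary results}

Throughout this section $X$ is an $n$-dimensional symmetric space. The function
$\lambda$ is nondecreasing, and by the triangle inequality
\begin{equation}\label{sub}
\lambda(m')\le j\lambda(m),\;\;\mbox{whenever}\;m'\le jm,\;j\in\{1,2,\dots\}.
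\end{equation}
We write $x_S$ for the restriction of $x\in\R^n$ to $S\subset[n]$.

\begin{lemma}\label{lsym}
Suppose that $X$ is $r$-convex and $x\in\R^n$. Then
\begin{equation}\label{sym1}
\|x_S\|_r\le\frac{|S|^{1/r}}{\lambda(|S|)}\|x\|,\;\;\mbox{for}\;\emptyset\neq S\subset[n],
\end{equation}
and for each partition $\cP$ of $[n]$ into $m$ cells
\begin{equation}\label{sym2}
\|x\|\le\lambda(m)\max_{S\in\cP}\|x_S\|_r.
\end{equation}
\end{lemma}
\begin{proof}
By $r$-convexity the formula $N(y):=\||y|^{1/r}\|^r$ defines a symmetric norm.
The average of $|x_S|^r$ over all permutations of $S$ is
$|S|^{-1}\|x_S\|_r^r1_S$. Hence
$$
|S|^{-1}\|x_S\|_r^r\lambda(|S|)^r\le N(|x_S|^r)\le\|x\|^r,
$$
which is (\ref{sym1}). Assume now that $\|x_S\|_r\le1$ for all $S\in\cP$. We can
pick one random element from each cell so that $i$ is picked with probability
at least $|x_i|^r$. If $I$ is the resulting set, then $|x|^r\le\E1_I$, and so
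$\|x\|^r\le\E N(1_I)=\lambda(m)^r$.
\end{proof}

\noindent
The next lemma is proved by the usual random construction of hash families
(compare \cite{FK}).

\begin{lemma}\label{lhash}
Let $\nu:=\lfloor\log_2n\rfloor+1$. There is a family $\cH$ of at most $\nu^2$
partitions of $[n]$ such that for each nonempty $I\subset[n]$ and $r\ge1$
\begin{equation}\label{hash}
\sum_{\cP\in\cH}\;\sum_{S\in\cP,\;S\cap I\neq\emptyset}\lambda(|S|)^r\ge\Big(\frac{K_r(X)\lambda(|I|)}{256}\Big)^r.
\end{equation}
\end{lemma}
\begin{proof}
Let $B\ge1$ be a power of $2$ with $32B\le n$. Divide $[n]$ into $32B$ cells
whose sizes differ by at most one, and so lie between $n/(64B)$ and $n/(16B)$.
Then apply a uniformly random permutation. Fix $J\subset[n]$ with $|J|=B$ and
reveal the positions of its elements one after another. When $j<B$ of them have
been revealed, the next one falls into an occupied cell with conditional
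probability at most $(n/16-j)/(n-j)\le1/16$. If $J$ meets fewer than $B/2$ cells,
this has happened more than $B/2$ times, an event of probability at most
$2^B16^{-B/2}=2^{-B}$.

Take $\nu$ independent partitions of this kind. There are at most $n^B$ sets
$J$, and $n^B2^{-B\nu}<1$. So we can fix $\nu$ partitions such that each
$B$-element set meets at least $B/2$ cells of one of them. Let $\cH$ consist of
these partitions, for all the above $B$, and of the partition into singletons.
Clearly $|\cH|\le\nu^2$.

Given $I$, let $B$ be the power of $2$ with $B\le|I|<2B$. We claim that some
$\cP\in\cH$ has at least $|I|/4$ cells which meet $I$, each of size at least
$n/(64|I|)$. If $32B\le n$, we use a $B$-element subset of $I$. Otherwise the
singletons have this property. By (\ref{sub}) the left-hand side of
(\ref{hash}) is at least
$$
\frac{|I|}{4}\Big(\frac{\lambda(\lceil n/|I|\rceil)}{64}\Big)^r,
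$$
and it remains to use the definition of $K_r(X)$.
\end{proof}

\section{An inequality for random roundings}

Fix $R>0$ and a nonempty finite set $T$. Suppose that to each $t\in T$ there is
assigned a mesh $\eps_t>0$ and a partition $\cP_t$ of $[n]$. We say that
$c=(c_t)_{t\in T}$, where $c_t=(c_{t,i})_{i\le n}\in\Z^n$, is a rounding of
$z\in\R^n$ if
$$
|z_i-\eps_tc_{t,i}|<\eps_t,\;\;\mbox{for}\;t\in T,\;i\in[n].
$$
Let $Q:=[-R,R]^n$ and let $\Omega$ be the finite set of all roundings of points
of $Q$.

\begin{proposition}\label{prop}
Let $X$ be a $2$-convex symmetric space of dimension $n$. Suppose that
$G:\Omega\to X$ and $L,D\ge0$ satisfy the following conditions:
\begin{enumerate}
\item[(a)] if $t\in T$, $S\in\cP_t$ and $c,c'\in\Omega$ differ only in entries
$(t,i)$ with $i\in S$, then $\|G(c)-G(c')\|\le L\eps_t\lambda(|S|)$;
\item[(b)] if $c$ is a rounding of $z\in Q$, then $\|G(c)-z\|\le D\lambda(n)$.
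\end{enumerate}
Then
$$
1\le\pi L|T|+\frac{\pi D}{R}.
$$
\end{proposition}
\begin{proof}
Put $\rho(s):=\cos^2(\pi s/2)$ for $|s|<1$ and $\rho(s):=0$ otherwise. The
function $\rho$ is of class $C^1$ and $\sum_{a\in\Z}\rho(s-a)=1$ for each $s$.
For $z\in Q$ let $c$ be the random rounding of $z$ with independent entries
and
$$
\P_z(c_{t,i}=a)=\rho(z_i/\eps_t-a),\;\;\mbox{for}\;a\in\Z.
$$
The random variables $\sigma_{t,i}:=(\rho'/\rho)(z_i/\eps_t-c_{t,i})$ satisfy
\begin{equation}\label{score}
\E_z\sigma_{t,i}=0,\;\;\;\E_z\sigma_{t,i}^2\le\pi^2.
\end{equation}
Indeed, with $s=z_i/\eps_t$ the first expectation is $\sum_a\rho'(s-a)$ and the
second is $\pi^2\sum_{|s-a|<1}\sin^2(\pi(s-a)/2)$.

We define $g(z):=\E_zG(c)$. This is a finite sum of $C^1$ functions. Since
$\rho'$ vanishes wherever $\rho$ does, differentiation term by term gives
\begin{equation}\label{div}
\dv g(z)=\sum_{t\in T}\frac1{\eps_t}\sum_{S\in\cP_t}\E_z\sum_{i\in S}\sigma_{t,i}G_i(c).
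\end{equation}
Fix $t$ and $S\in\cP_t$. Let $c'$ be obtained from $c$ by drawing the entries
$(t,i)$, $i\in S$, again and independently. Then $c'$ is a rounding of $z$ which
is independent of $(\sigma_{t,i})_{i\in S}$. By (\ref{score}) we may replace
$G_i(c)$ by $G_i(c)-G_i(c')$ in the corresponding term of (\ref{div}). Condition
(a) and the inequality (\ref{sym1}) with exponent $2$ show that
$$
\|(G(c)-G(c'))_S\|_2\le L\eps_t|S|^{1/2}.
$$
By the Cauchy--Schwarz inequality and (\ref{score}) we get
$$
\Big|\E_z\sum_{i\in S}\sigma_{t,i}G_i(c)\Big|\le\pi L\eps_t|S|.
$$
The sizes of the cells of $\cP_t$ add up to $n$, therefore
\begin{equation}\label{up}
|\dv g(z)|\le\pi L|T|n,\;\;\mbox{for}\;z\in Q.
\end{equation}

Now we integrate against the probability density
$\omega(z):=R^{-n}\prod_i\rho(z_i/R)$, which vanishes on the boundary of $Q$. We
have $\int_Q\|\nabla\omega\|_2^2/\omega=\pi^2n/R^2$, hence
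$\int_Q\|\nabla\omega\|_2\le\pi\sqrt n/R$. By (b) and (\ref{sym1}) we also have
$\|g(z)-z\|_2\le D\sqrt n$ on $Q$. So the divergence theorem yields
$$
\int_Q(n-\dv g(z))\,\omega(z)dz=\int_Q\langle g(z)-z,\nabla\omega(z)\rangle dz\le\frac{\pi Dn}{R}.
$$
Together with (\ref{up}) this is the assertion.
\end{proof}

\section{Proof of Theorem \ref{th1}}

\begin{proof}[Proof of the first part]
Denote $\alpha:=p/r$ and $K:=K_r(X)$. The choice $B=1$ shows that
$K\le\lambda(n)\le n$. Let $R=2^J$ be the least power of $2$ with $R\ge16n$ and
let $\cH$ be the family from Lemma \ref{lhash}. We use the setting of the
previous section with
$$
T:=\{0,1,\dots,J\}\times\cH,\;\;\;\eps_{(j,\cP)}:=2^j,\;\;\;\cP_{(j,\cP)}:=\cP.
$$
Note that $|T|\le C\log^3n$. For each $c\in\Omega$ we fix a point $z(c)\in Q$ of
which $c$ is a rounding.
\smallskip

\noindent{\bf Step 1. The sets and the map.} We define a metric $d$ on $\Omega$
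by
$$
d(c,c')^r:=\sum_{t\in T}\;\sum_{S\in\cP_t,\;(c_t)_S\neq(c'_t)_S}(\eps_t\lambda(|S|))^r.
$$
Choose pairwise distinct coordinate vectors of $\ell_p$, denoted by
$\mathbf e_{t,S,m}$ for $t\in T$, $S\in\cP_t$, $m\in\Z^S$, and by $\mathbf e_c$
for $c\in\Omega$. With $\Delta:=K\lambda(n)$ we put
$$
\Phi(c):=2^{-1/p}\sum_{t\in T}\sum_{S\in\cP_t}(\eps_t\lambda(|S|))^{r/p}\,\mathbf e_{t,S,(c_t)_S},\;\;\;\;
a(c):=\Phi(c)+\Delta^{r/p}\mathbf e_c.
$$
For distinct $c,c'\in\Omega$ we then have
\begin{gather}
\|\Phi(c)-\Phi(c')\|_p^\alpha=d(c,c'),\;\;\;\;\|a(c)-\Phi(c)\|_p^\alpha=\Delta,\label{d1}\\
\|a(c)-a(c')\|_p^\alpha=(d(c,c')^r+2\Delta^r)^{1/r}.\label{d2}
\end{gather}
Let $A:=a(\Omega)$, $V:=A\cup\Phi(\Omega)$ and $f_0(a(c)):=z(c)$.

To count the points, fix $t_0\in T$ with $\eps_{t_0}=1$. The vector $c_{t_0}$
takes at most $(2R+1)^n$ values. When it is given, each entry $c_{t,i}$ takes at
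most $4$ values, because $|\eps_tc_{t,i}-c_{t_0,i}|<2\eps_t$. Hence
$|V|\le2(2R+1)^n4^{n|T|}$, and so $\log|V|\le Cn\log^3n$.
\smallskip

\noindent{\bf Step 2. The constant of $f_0$.} Fix distinct $c,c'\in\Omega$ and
let $y:=z(c)-z(c')$. Since $|y_i|\le2R$, every $i$ with $|y_i|\ge2$ belongs to
exactly one of the sets
$$
I_j:=\{i:\;2^{j+1}\le|y_i|<2^{j+2}\},\;\;\;0\le j\le J.
$$
If $i\in I_j$ and $\eps_t=2^j$, then $c_{t,i}\neq c'_{t,i}$, as otherwise we
would have $|y_i|<2\eps_t$. Thus for such $t$ every cell of $\cP_t$ which meets
$I_j$ contributes to $d(c,c')$. With the convention $\lambda(0)=0$, Lemma
\ref{lhash} gives
$$
d(c,c')^r\ge\Big(\frac{K}{256}\Big)^r\sum_{j=0}^J(2^j\lambda(|I_j|))^r.
$$
The sets $I_j$ are disjoint and $X$ is $r$-convex, therefore
$$
\|y\|\le2\lambda(n)+\Big(\sum_{j=0}^J(2^{j+2}\lambda(|I_j|))^r\Big)^{1/r}
\le\frac{2\Delta+1024\,d(c,c')}{K}.
$$
In view of (\ref{d2}) this shows that $[f_0]_\alpha\le1026/K$.
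\smallskip

\noindent{\bf Step 3. The constant of an extension.} Let $F_0:V\to X$ extend
$f_0$, and let $L:=[F_0]_\alpha$, $G:=F_0\circ\Phi$. By (\ref{d1}) the map $G$
satisfies condition (a) of Proposition \ref{prop}, and
$\|G(c)-z(c)\|\le L\Delta$. If $c$ is a rounding of $z$, then
$\|z-z(c)\|_\infty<2$, since $\eps_{t_0}=1$. Hence (b) holds with $D=LK+2$. The
proposition and the inequalities $K\le n\le R/16$ give
$$
1\le\pi L|T|+\frac{\pi(LK+2)}{R}\le\pi L(|T|+1)+\frac12.
$$
So $L\ge1/(C\log^3n)$, and the map $f:=(K/1026)f_0$ has the required properties.
\end{proof}

\begin{proof}[Proof of the second part]
We use the classical fact that for $2\le r<\infty$ a $(2/r)$-H\"older map from a
subset of a Hilbert space into $\ell_r^m$ extends to the whole space with the
same constant. For $r=2$ this is Kirszbraun's theorem; for the general case see
\cite{WW}.

Let $A\subset\ell_2$ and $f:A\to X$ with $[f]_{2/r}\le1$. Fix $B$ and divide
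$[n]$ into $\lceil n/B\rceil$ cells of size at most $B$. Each cell $S$ lies in a
set of size $B$. So by (\ref{sym1}) the map $a\mapsto f(a)_S$ has constant at
most $B^{1/r}/\lambda(B)$ as a map into $\ell_r^{|S|}$. We extend these maps
separately and put them together. By (\ref{sym2}) the resulting extension has
constant at most $B^{1/r}\lambda(\lceil n/B\rceil)/\lambda(B)$.
\end{proof}

\section{The lower estimate for finite sets}

For $q>2r$ the space $\ell_q^n$ is not the best target available inside
$\ell_q$. We use instead the following result of H.~Rosenthal (\cite{Ros},
Theorem 4). If $2<q<\infty$ and $0<w\le1$, then $\R^n$ with the norm
$\max\{\|x\|_q,w\|x\|_2\}$ is isomorphic to a complemented subspace of $\ell_q$,
and the constants of the isomorphism and of the projection depend only on $q$.

\begin{proof}[Proof of the left inequality in (\ref{main})]
Fix $0\le b\le1$ and let $X$ be the above space with $w=n^{-bv}$. It is symmetric
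and $2$-convex. Its identity factors through $\ell_q$, so
\begin{equation}\label{fact}
e_k(\ell_p,X)\le C_{p,q}\,e_k(\ell_p,\ell_q).
\end{equation}
Extend $\lambda$ to real arguments by $\lambda(x)=\max\{x^{1/q},wx^{1/2}\}$.
Then $\lambda(n^s)=n^{s/2-v\min\{s,b\}}$ for $0\le s\le1$. Writing $B=n^s$ we
obtain $K_r(X)\ge n^{1/r-1/2+\min\psi}$, where
$$
\psi(s):=u(1-s)+v\min\{s,b\}-v\min\{1-s,b\},\;\;\;0\le s\le1.
$$
The function $\psi$ is piecewise linear, so its minimum is attained at one of
the points $0,b,1-b,1$. Moreover $\psi(s)+\psi(1-s)=u$ and $\psi(1)=vb$. We
check that $\min\psi=\gamma$ for a suitable $b$.
\smallskip

\noindent{\bf Case 1: $2v\le u$.} We take $b=1$. Then $\psi(1)=v\le u-v=\psi(0)$.
\smallskip

\noindent{\bf Case 2: $v\le u\le2v$.} We take $b=v/(3v-u)\in[1/2,1]$. Then
$$
\psi(1-b)=ub-v(2b-1)=vb=\psi(1).
$$
The other two values equal $u-vb$, which is at least $vb$ because
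$(u-v)(2v-u)\ge0$.
\smallskip

\noindent{\bf Case 3: $u\le v$.} We take $b=u/(u+v)\le1/2$. Then
$\psi(0)=\psi(1-b)=ub$ and $\psi(b)=\psi(1)=vb\ge ub$.
\smallskip

\noindent
The first part of Theorem \ref{th1}, used with the domain $\ell_r$, provides
sets $A\subset V\subset\ell_r$ and a Lipschitz map $f:A\to X$. If $p\le2$, then
$\ell_r=\ell_p$. If $p>2$, then $r=2$ and $V$ embeds into $\ell_p$ with distortion
$2$ by Dvoretzky's theorem. In both cases
$$
e_k(\ell_p,X)\ge\frac{n^{1/r-1/2+\gamma}}{C\log^3n},\;\;\mbox{provided that}\;\log k\ge Cn\log^3n.
$$
For large $k$ we take $n=\lfloor\log k/(C(\log\log k)^3)\rfloor$. Since
$\gamma\le u$, the exponent $1/r-1/2+\gamma$ is at most $1/2$, and the claim
follows from (\ref{fact}). For the remaining $k$ it is enough to note that
$e_k\ge1$.
\end{proof}

\section{Some martingale tools}

We need two forms of Pisier's martingale inequalities \cite{Pis}; for the
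constants see \cite{Bal} and \cite{NPSS}. Let $(N_s)_{s\ge1}$ be a martingale
with values in $\ell_t$, and put $N_0:=0$, $dN_s:=N_s-N_{s-1}$. Then
\begin{align}
\sum_{s\ge1}\E\|dN_s\|_t^2&\le\frac{C}{t-1}\sup_s\E\|N_s\|_t^2,\;\;\mbox{for}\;1<t\le2,\label{cot}\\
\sup_s\E\|N_s\|_t^2&\le Ct\sum_{s\ge1}\E\|dN_s\|_t^2,\;\;\mbox{for}\;2\le t<\infty.\label{typ}
\end{align}

\begin{lemma}\label{lmart}
Let $k\ge3$, $2\le q<\infty$, and let $y_1,\dots,y_k$ belong to the unit ball of
$\ell_q$. If $(N_s)_{s\ge1}$ is a martingale in $\R^k$ and $N_0=0$, then
$$
\sum_{s\ge1}\E\Big\|\sum_{j=1}^kdN_s(j)y_j\Big\|_q^2\le(C\log k)^{1-2/q}\sup_s\E\|N_s\|_1^2.
$$
\end{lemma}
\begin{proof}
We may assume that the supremum equals $1$, that the martingale has finitely many
steps, and that $y_j\in\ell_q^m$. Consider the linear operator
$$
(y_j)_{j\le k}\mapsto\Big(\sum_jdN_s(j)y_j\Big)_{s\ge1}
$$
from $\ell_\infty^k(\ell_q^m)$ to $L_2(\ell_q^m)$, with complex scalars. Here
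$L_2$ is taken over the product of the probability and the counting measure in
$s$. For $q=2$ its norm is at most $1$, because martingale differences are
orthogonal. For $q=\infty$ the square of its norm is at most
$\sum_s\E\|dN_s\|_1^2$. With $t=1+1/\log k$ we have
$\|x\|_t\le\|x\|_1\le3\|x\|_t$ on $\R^k$, so by (\ref{cot}) this sum is at most
$C\log k$. The Riesz--Thorin theorem for mixed norms \cite{BP} gives the
assertion.
\end{proof}

\noindent
We also use the duality lemma of K.~Ball (\cite{Bal}, Lemma 1.1), in the
following form.

\begin{lemma}\label{lball}
Let $A$ be a finite subset of a Banach space $Y$, let $1<q<\infty$ and
$f:A\to\ell_q$. Suppose that for each finite $V$ with $A\subset V\subset Y$ and
each symmetric $h:V\times V\to[0,\infty)$ there is an extension $F:V\to\ell_q$
of $f$ such that
$$
\sum_{x,y\in V}h(x,y)\|F(x)-F(y)\|_q^2\le M^2\sum_{x,y\in V}h(x,y)\|x-y\|^2.
$$
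Then $f$ has an $M$-Lipschitz extension to $Y$.
\end{lemma}

\section{The upper estimate for finite sets}

In this section $p\ge2$, so that $r=2$. Following Ball \cite{Bal}, we extend by
means of a Markov chain.

\begin{proof}[Proof of the right inequality in (\ref{main}) for $p\ge2$]
Let $A\subset\ell_p$, $1\le|A|\le k$, and let $f:A\to\ell_q$ be $1$-Lipschitz. Fix
$V$ and $h$ as in Lemma \ref{lball}. Our extension will take values in the convex
hull of $f(A)$, so by compactness we may assume that $h>0$. Denote
$$
h(x):=\sum_yh(x,y),\;\;\;\;\cE:=\sum_{x,y}h(x,y)\|x-y\|_p^2.
$$
Let $(Z_s)_{s\ge0}$ be the Markov chain on $V$ with transition probabilities
$h(x,y)/h(x)$, and let $\tau:=\min\{s\ge1:Z_s\in A\}$. Let $\mu$ be the
distribution of the path $(Z_0,\dots,Z_\tau)$ under the finite measure
$\sum_{a\in A}h(a)\P_a$. A path $(x_0,\dots,x_m)$ which meets $A$ exactly at its
ends has measure
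$$
\prod_{0\le s<m}h(x_s,x_{s+1})\Big/\prod_{0<s<m}h(x_s).
$$
Hence $\mu$ is invariant under the reversal of paths. Reversing initial segments
we see that $\mu(Z_s=x,\,s<\tau)=h(x)\P_x(\tau=s)$ for $x\notin A$ and $s\ge1$.
So $\sum_{s\ge0}\mu(Z_s=x,\,s<\tau)=h(x)$ for all $x\in V$, and consequently
\begin{equation}\label{cycle}
\int\sum_{s<\tau}\varphi(Z_s,Z_{s+1})\,d\mu=\sum_{x,y}h(x,y)\varphi(x,y),\;\;\mbox{for}\;\varphi\ge0.
\end{equation}

\noindent{\bf Step 1. The target.} Let $H_x$ be the distribution of the first
point of $A$ visited by the chain started at $x$, so that $H_a=\delta_a$ for
$a\in A$. We define
$$
F(x):=\sum_{b\in A}H_x(b)f(b).
$$
Fix $a\in A$ and put $N_s(b):=\|b-a\|_pH_{Z_{s\wedge\tau}}(b)$. Under $\P_a$ we
have $N_0=0$, the sequence $(N_s)_{s\ge1}$ is a bounded martingale in $\R^A$,
and its limit has $\ell_1$ norm $\|Z_\tau-a\|_p$. Moreover
$$
F(Z_{s\wedge\tau})-f(a)=\sum_{b\neq a}N_s(b)\frac{f(b)-f(a)}{\|b-a\|_p}.
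$$
We apply Lemma \ref{lmart}, multiply by $h(a)$ and sum over $a$. By (\ref{cycle})
this gives
\begin{equation}\label{targ}
\sum_{x,y}h(x,y)\|F(x)-F(y)\|_q^2\le(C\log k)^{1-2/q}\int\|Z_\tau-Z_0\|_p^2\,d\mu.
\end{equation}

\noindent{\bf Step 2. The domain.} We split $Z_\tau-Z_0$ into a forward and a
backward martingale, as in \cite{NPSS}. Let $\beta(x):=\E_x(Z_1-x)$ and
$$
W:=Z_\tau-Z_1-\sum_{0<s<\tau}\beta(Z_s),\;\;\;\;
W':=Z_0-Z_{\tau-1}-\sum_{0<s<\tau}\beta(Z_s).
$$
The vector $W$ is the sum over $s\ge1$ of the martingale differences
$(Z_{s+1}-Z_s-\beta(Z_s))1_{s<\tau}$. By (\ref{typ}), the Jensen inequality and
(\ref{cycle}) we get $\int\|W\|_p^2d\mu\le Cp\cE$. The reversal of paths turns
$W$ into $W'$, so $W'$ obeys the same bound. Finally
$$
2(Z_\tau-Z_0)=W-W'+(Z_1-Z_0)+(Z_\tau-Z_{\tau-1}),
$$
and by (\ref{cycle}) the squared norm of each of the last two terms has integral
at most $\cE$. Hence $\int\|Z_\tau-Z_0\|_p^2d\mu\le Cp\cE$. Together with
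(\ref{targ}) and Lemma \ref{lball} this yields
\begin{equation}\label{hilb}
e_k(\ell_p,\ell_q)\le C\sqrt p\,(\log k)^{1/2-1/q}.
\end{equation}
\end{proof}

\section{The case of $p<2$}

Here $r=p$. We reduce the problem to the Hilbert domain by the stable weights of
Marcus and Pisier \cite{MP}; see also \cite{LN}.

\begin{proof}[Proof of the right inequality in (\ref{main}) for $1<p<2$]
Let $f:A\to\ell_q$ be $1$-Lipschitz, $|A|\le k$. By weak compactness it suffices
to extend $f$ to a finite set $V\supset A$, and by approximation we may assume
that $V\subset\ell_p^m$.

Let $\theta,\theta_1,\dots,\theta_m$ be independent positive random variables
with the Laplace transform $\exp(-t^{p/2})$. Since $p>1$, we have
$\E\sqrt\theta<\infty$. Comparing Laplace transforms we see that
$\sum_i\theta_ix_i^2$ is distributed as $\theta\|x\|_p^2$. Let $\eta_i$ be the
least integer power of $2$ with $\eta_i\ge\sqrt{\theta_i}$, and put
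$Ux:=(\eta_ix_i)_{i\le m}$. The random operator $U$ takes countably many values
and
$$
\E\|Ux\|_2\le2\|x\|_p\,\E\sqrt\theta.
$$
Let $t:=(6\log k)^{2/p}$ and $\delta:=\frac12(6\log k)^{1-2/p}$. The Markov
inequality gives
$$
\P(\theta\le\delta)\le\exp(t\delta-t^{p/2})=k^{-3}.
$$
Therefore the event
$$
\Gamma:=\{\|Ua-Ub\|_2\ge\sqrt\delta\,\|a-b\|_p\;\mbox{ for all }a,b\in A\}
$$
has probability at least $1/2$. On $\Gamma$ the map $Ua\mapsto f(a)$ is
$\delta^{-1/2}$-Lipschitz. By (\ref{hilb}) it has an extension
$F_U:\ell_2^m\to\ell_q$ with constant at most
$C\delta^{-1/2}(\log k)^{1/2-1/q}$. The map $F(x):=\E(F_U(Ux)\,|\,\Gamma)$ extends
$f$, and
$$
[F]_1\le C\delta^{-1/2}(\log k)^{1/2-1/q}\,\E\sqrt\theta\le C_{p,q}(\log k)^{1/p-1/q}.
$$
This finishes the proof of Theorem \ref{th2}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bal} K. Ball, Markov chains, Riesz transforms and Lipschitz maps,
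{\it Geom. Funct. Anal.} 2 (1992), 137--172.

\bibitem{BP} A. Benedek and R. Panzone, The spaces $L^P$, with mixed norm,
{\it Duke Math. J.} 28 (1961), 301--324.

\bibitem{FK} M. L. Fredman and J. Koml\'os, On the size of separating systems and
families of perfect hash functions, {\it SIAM J. Algebraic Discrete Methods} 5
(1984), 61--68.

\bibitem{JL} W. B. Johnson and J. Lindenstrauss, Extensions of Lipschitz mappings
into a Hilbert space, {\it Contemp. Math.} 26 (1984), 189--206.

\bibitem{JLS} W. B. Johnson, J. Lindenstrauss and G. Schechtman, Extensions of
Lipschitz maps into Banach spaces, {\it Israel J. Math.} 54 (1986), 129--138.

\bibitem{Kir} M. D. Kirszbraun, \"Uber die zusammenziehende und Lipschitzsche
Transformationen, {\it Fund. Math.} 22 (1934), 77--108.

\bibitem{LN} J. R. Lee and A. Naor, Extending Lipschitz functions via random
metric partitions, {\it Invent. Math.} 160 (2005), 59--95.

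\bibitem{Lin} J. Lindenstrauss, On nonlinear projections in Banach spaces,
{\it Michigan Math. J.} 11 (1964), 263--287.

\bibitem{LT} J. Lindenstrauss and L. Tzafriri, {\it Classical Banach Spaces II},
Springer, 1979.

\bibitem{MP} M. B. Marcus and G. Pisier, Characterizations of almost surely
continuous $p$-stable random Fourier series and strongly stationary processes,
{\it Acta Math.} 152 (1984), 245--301.

\bibitem{McS} E. J. McShane, Extension of range of functions,
{\it Bull. Amer. Math. Soc.} 40 (1934), 837--842.

\bibitem{MN} M. Mendel and A. Naor, Spectral calculus and Lipschitz extension for
barycentric metric spaces, {\it Anal. Geom. Metr. Spaces} 1 (2013), 163--199.

\bibitem{Nao1} A. Naor, A phase transition phenomenon between the isometric and
isomorphic extension problems for H\"older functions between $L_p$ spaces,
{\it Mathematika} 48 (2001), 253--271.

\bibitem{Nao2} A. Naor, De-H\"oldering factorization, arXiv:2609.07564.

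\bibitem{NPSS} A. Naor, Y. Peres, O. Schramm and S. Sheffield, Markov chains in
smooth Banach spaces and Gromov-hyperbolic metric spaces, {\it Duke Math. J.} 134
(2006), 165--197.

\bibitem{NR} A. Naor and Y. Rabani, On Lipschitz extension from finite subsets,
{\it Israel J. Math.} 219 (2017), 115--161.

\bibitem{NRe} A. Naor and K. Ren, Euclidean embedding, randomized clustering, and
Lipschitz extension for finite and doubling subsets of $L_p$ when $p>2$,
arXiv:2502.10543.

\bibitem{Pis} G. Pisier, Martingales with values in uniformly convex spaces,
{\it Israel J. Math.} 20 (1975), 326--350.

\bibitem{Ros} H. P. Rosenthal, On the subspaces of $L^p$ $(p>2)$ spanned by
sequences of independent random variables, {\it Israel J. Math.} 8 (1970),
273--303.

\bibitem{WW} J. H. Wells and L. R. Williams, {\it Embeddings and Extensions in
Analysis}, Springer, 1975.

\end{thebibliography}

\end{document}
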